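\documentclass[leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Th]{Remark}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\ci}{\mathcal{I}}
\newcommand{\cj}{\mathcal{J}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cz}{\mathcal{Z}}
\newcommand{\crr}{\mathcal{R}}
\newcommand{\va}{\varphi}
\newcommand{\vep}{\varepsilon}
\newcommand{\tfs}{T_{\va,\cs}}
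\newcommand{\mob}{\boldsymbol{\mu}}
\newcommand{\eul}{\boldsymbol{\phi}}
\newcommand{\raz}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\var}{\operatorname{var}}

\title{Prime number theorems along ergodic sequences\\ for uniquely ergodic actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\va\colon\T\to\R$ be an ergodic cocycle of bounded variation over a rotation $Tx=x+\alpha$, whose ergodic sums grow at most like a power of $\log n$ (this is automatic for almost every $\alpha$). We show that for each uniquely ergodic flow $\cs=(S_t)_{t\in\R}$, of arbitrary entropy, every orbit of the Rokhlin extension $\tfs(x,y)=(Tx,S_{\va(x)}y)$ is equidistributed along the primes. For every irrational $\alpha$, the same holds for all totally ergodic compact group extensions given by cocycles of bounded variation. Finally, for almost every $\alpha$ and for cocycles which create no new eigenvalues, we find the exact regularity at which such a theorem breaks down: the modulus of continuity $o(1/\log(1/\delta))$ is sufficient, while $O(1/\log(1/\delta))$ is not.
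\end{abstract}

\tableofcontents

\section{Introduction}
Let $S$ be a map of a compact metric space $Y$ preserving a probability measure $\nu$. One says that $S$ satisfies a {\em prime number theorem} (PNT) if
\beq\label{pnt}
\lim_{N\to\infty}\frac1{\pi(N)}\sum_{p\leq N}g(S^py)=\int_Yg\,d\nu
\eeq
for each $g\in C(Y)$ and {\em each} $y\in Y$; the letter $p$ always stands for a prime. This is the counterpart for primes of Sarnak's M\"obius disjointness, but it is much more fragile. It fails for some continuous, uniquely ergodic Anzai skew products which are M\"obius disjoint \cite{KLR}. Moreover, the K\'atai--Bourgain--Sarnak--Ziegler criterion, through which joinings enter the study of the M\"obius function, says nothing about primes.

A PNT is known for irrational rotations (Vinogradov), nilsystems \cite{GT}, several systems coming from digital expansions \cite{MR,Mu,DMS} and some special smooth flows on the torus \cite{Ka}. Kanigowski, Lema\'nczyk and Radziwi\l\l\ \cite{KLR} proved it for the uniquely ergodic skew products $(x,y)\mapsto(x+\alpha,y+\va(x))$ of $\T^2$ with $\va$ real analytic and of zero mean. They asked how far the regularity of $\va$ can be lowered.

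Our starting point is the paper \cite{KL} of Ku\l aga-Przymus and Lema\'nczyk. Given an irrational rotation $Tx=x+\alpha$ of $\T=\R/\Z$, a cocycle $\va\colon\T\to\R$ and a continuous flow $\cs=(S_t)_{t\in\R}$ on a compact metric space $Y$, they study the {\em Rokhlin extension}
$$
\tfs(x,y)=(Tx,S_{\va(x)}y),\qquad \tfs^n(x,y)=(T^nx,S_{\va^{(n)}(x)}y),
$$
where $\va^{(n)}=\va+\va\circ T+\ldots+\va\circ T^{n-1}$. They find pairs $(\alpha,\va)$ for which $\tfs$ is M\"obius disjoint simultaneously for all uniquely ergodic flows $\cs$, whatever their entropy. We show that the same universality holds for the primes themselves, and for a large, explicit set of parameters. Recall that $\va$ is {\em ergodic} if the map $(x,t)\mapsto(Tx,t+\va(x))$ is ergodic for Lebesgue measure on $\T\times\R$. Let $\mu$ denote Lebesgue measure on $\T$.

\vspace{1ex}

{\bf Theorem~A.} {\em Let $\va\colon\T\to\R$ be an ergodic cocycle of bounded variation such that, for some $C>0$,
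\beq\label{growth}
\sup_{x\in\T}|\va^{(n)}(x)|\leq C\log^C(n+2)\quad\text{for all }n\geq0.
\eeq
Then for each continuous flow $\cs$ on a compact metric space $Y$ and each $F\in C(\T\times Y)$,
$$
\frac1{\pi(N)}\sum_{p\leq N}F(\tfs^p(x,y))-\frac1N\sum_{n\leq N}F(\tfs^n(x,y))\to0
$$
uniformly in $(x,y)$. If $\cs$ is uniquely ergodic, with the invariant measure $\nu$, then $\tfs$ satisfies a PNT with respect to $\mu\otimes\nu$.}

\vspace{1ex}

\noindent (The proof is in Subsection~\ref{s:rok}.) An ergodic cocycle of bounded variation has zero mean. Hence, by the Denjoy--Koksma inequality, \eqref{growth} is automatic when the $j$th partial quotient of $\alpha$ is bounded by a polynomial in $j$. This covers almost every $\alpha$ and all $\alpha$ of bounded type.

The affine cocycle $\va(x)=\{x\}-\frac12$, considered in \cite{KL}, is ergodic over every irrational rotation \cite{HL}. It gives a completely explicit sequence.

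\vspace{1ex}

{\bf Corollary~B.} {\em Assume that the partial quotients of $\alpha$ grow at most polynomially, and let $c_n=\sum_{j<n}(\{j\alpha\}-\frac12)$. Then for each uniquely ergodic homeomorphism $R$ of a compact metric space $Y$, with the invariant measure $\nu$, each $g\in C(Y)$ and each $y\in Y$,
\beq\label{homeo}
\frac1{\pi(N)}\sum_{p\leq N}g(R^{[c_p]}y)\to\int_Yg\,d\nu.
\eeq
Moreover, uniformly over all $1$-Lipschitz functions $\psi\colon\R\to[-1,1]$,
\beq\label{lip}
\frac1{\pi(N)}\sum_{p\leq N}\psi(c_p)-\frac1N\sum_{n\leq N}\psi(c_n)\to0.
\eeq}

\noindent No rescaling of $c_n$ is made in \eqref{lip}. In particular, Beck's central limit theorem for $(c_n)$ with $\alpha$ quadratic \cite{Be} remains true along the primes.

When the fibres are isometric, no Diophantine condition is needed, and the cocycle need not be Abelian. Let $G$ be a compact metric group. We say that $\va\colon\T\to G$ has {\em bounded variation} if $\chi\circ\va$ has bounded variation for each irreducible unitary representation $\chi$ of $G$. Set $T_\va(x,g)=(Tx,\va(x)g)$.

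\vspace{1ex}

{\bf Theorem~C.} {\em Let $\alpha$ be any irrational number and let $\va\colon\T\to G$ have bounded variation. If $T_\va$ is totally ergodic for Haar measure (for connected $G$, ergodicity is enough), then $T_\va$ satisfies a PNT, uniformly in the initial point.}

\vspace{1ex}

\noindent For $G=\T$, this replaces analyticity in the theorem of \cite{KLR} by bounded variation, with discontinuities allowed. The degree of $\va$ is arbitrary. For instance, by Furstenberg's theorem \cite{Fu}, every Lipschitz skew product of non-zero degree over every irrational rotation satisfies a PNT. Unlike the analytic skew products of \cite{KLR}, these systems are not rigid.

For a typical rotation we can locate the threshold of regularity. For $G$ a compact Lie group with an invariant Riemannian metric, let $\omega_\va$ denote the modulus of continuity of $\va$. We say that $\va$ {\em creates no new eigenvalues} if $T_\va$ has continuous spectrum on $L^2(\T\times G)\ominus L^2(\T)$.

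\vspace{1ex}

{\bf Theorem~D.} {\em
\begin{enumerate}[(i)]
\item For almost every $\alpha$ the following holds. Whenever $G$ is a compact Lie group, $\va\colon\T\to G$ creates no new eigenvalues and $\omega_\va(\delta)=o(1/\log(1/\delta))$, the extension $T_\va$ satisfies a PNT.
\item For every irrational $\alpha$ there is $\va\colon\T\to\T$ which creates no new eigenvalues, has $\omega_\va(\delta)=O(1/\log(1/\delta))$, and for which $T_\va$ does not satisfy a PNT.
\end{enumerate}}

\noindent Part (ii) is a quantitative form of the continuous counterexample in \cite{KLR}. We do not know whether (i) holds for every $\alpha$, even for H\"older cocycles.

Theorems~A and~C come from one estimate, Theorem~\ref{t:main}, which is uniform in $\alpha$. The correlation at distance $h$ of a cocycle of bounded variation is a function of $n\alpha$ whose frequencies are essentially of size $O(|h|)$. In a bilinear sum over $n=dm$ these frequencies are dilated by $d$, and the dilates by different primes $d$ hardly overlap. Only the zero frequency survives, and it is a Fourier coefficient of the spectral measure of the cocycle. We therefore filter out the few short arcs on which this measure is large. The part which has been removed is locally a short trigonometric polynomial, and a theorem of Matom\"aki, Radziwi\l\l, Shao, Tao and Ter\"av\"ainen \cite{MRSTT} applies to it.

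Several ingredients are borrowed. Differencing the long variable of a bilinear sum, so that the ``high digits'' cancel, is the first step of the method of Mauduit and Rivat \cite{MR}. The approximation of an orbit by a periodic sequence times a slowly varying phase is central in \cite{KLR}. Discarding a narrow range of bilinear sums by an upper bound sieve follows Duke, Friedlander and Iwaniec \cite{DFI}.

\section{Basic notions: cocycle, spectral measure, Rokhlin extension}
\subsection{Unitary cocycles}
We write $e(t)=e^{2\pi it}$ and $\|t\|$ for the distance from $t$ to $\Z$. The symbol $\E$ denotes an average. In particular, $\E_N$ is the average over $N<n\leq2N$, and
$$\widehat u_N(\xi):=\E_N\,e(\xi n)u(n).$$
For $k\times k$ matrices, $|X|$ is the operator norm and $\langle X,X'\rangle=\frac1k\operatorname{tr}(XX'^*)$. Thus $|\langle X,X'\rangle|\leq|X||X'|$ and $|X|^2\leq k\langle X,X\rangle$. All implied constants may depend on $k$.

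Given $\Phi\colon\T\to U(k)$, define $\Phi^{(n)}$, $n\in\Z$, by $\Phi^{(0)}=\mathrm{Id}$ and $\Phi^{(n+1)}(x)=\Phi(T^nx)\Phi^{(n)}(x)$. For a fixed $x\in\T$, we set
$$A(n)=\Phi^{(n)}(x),\qquad \kappa_h=\langle\Phi^{(h)},\mathrm{Id}\rangle.$$
Then $A(n+h)=\Phi^{(h)}(T^nx)A(n)$, so
\beq\label{corr}
\langle A(n+h),A(n)\rangle=\kappa_h(T^nx).
\eeq
Since $\int\langle\Phi^{(h)},\Phi^{(h')}\rangle\,d\mu=\int\kappa_{h-h'}\,d\mu$, there is a probability measure $\sigma$ on $\T$, the {\em spectral measure} of $\Phi$, with
$$\widehat\sigma(h):=\int e(h\theta)\,d\sigma(\theta)=\int\kappa_h\,d\mu.$$

\subsection{Cocycles of bounded variation}
Assume that the total variation of $\Phi$ on $\T$ satisfies $\Var\Phi\leq V$. Let $\Var(y,\eta)$ be the variation of $\Phi$, viewed as a periodic function on $\R$, on $[y-\eta,y+\eta]$. Counting how many times a point is covered gives
\beq\label{cover}
\sum_{i\bmod q}\Var(y+i/q,\eta)\ll V(1+q\eta).
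\eeq

\begin{Lemma}\label{l:bloch}
Let $(a,q)=1$ and $\theta:=|q\alpha-a|\leq1/q$. For an interval of integers $\ci$, put
$$\Gamma(n)=A(n)^{-1}A(n+q),\qquad\var(\ci)=\sum_{n\in\ci}|\Gamma(n+1)-\Gamma(n)|.$$
Then:
\begin{enumerate}[(i)]
\item $\var(\ci)\ll V(1+|\ci|\theta)$;
\item if $n,\,n+jq,\,n'\in\ci$, then $|A(n+jq)-A(n)\Gamma(n')^j|\leq|j|\var(\ci)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By unitarity, $|\Gamma(n+1)-\Gamma(n)|=|\Phi(T^{n+q}x)-\Phi(T^nx)|$. When $n\in\ci$ runs over one class modulo $q$, the arcs from $T^nx$ to $T^{n+q}x$ follow one another and form an arc of length at most $(|\ci|/q+1)\theta$. The initial points of these $q$ long arcs lie within $1/q$ of distinct points of a coset of $\frac1q\Z$. Now (i) follows from \eqref{cover}.

For $j\geq0$ we have $A(n+jq)=A(n)\Gamma(n)\Gamma(n+q)\cdots\Gamma(n+(j-1)q)$, and each factor $\Gamma$ is within $\var(\ci)$ of $\Gamma(n')$. For $j<0$, exchange $n$ and $n+jq$.
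\end{proof}

\subsection{Rokhlin extensions by ergodic cocycles}
The case $\xi=0$ of the next lemma is essentially due to Lema\'nczyk and Lesigne \cite{LL}.

\begin{Lemma}\label{l:rok}
Let $\va\colon\T\to\R$ be an ergodic cocycle of bounded variation, $\cs$ a continuous flow on $Y$, $F\in C(\T\times Y)$ and $b(n)=F(\tfs^n(x,y))$. Then $\widehat b_N(\xi)\to0$ for each rational $\xi\in\T\setminus\{0\}$. If $\cs$ is uniquely ergodic, then $\E_Nb\to\int F\,d(\mu\otimes\nu)$. Both limits are uniform in $(x,y)$.
\end{Lemma}
\begin{proof}
Let $\xi\in\T$ be rational. Let $\lambda$ be a weak limit of the measures $\E_N\,e(\xi n)\delta_{\tfs^n(x,y)}$ along a sequence $N\to\infty$, with $(x,y)$ allowed to depend on $N$. It is dominated by a limit of the untwisted measures, whose projection on $\T$ is $\mu$. Hence $\lambda=\int\delta_x\otimes\lambda_x\,d\mu(x)$, with complex measures $\lambda_x$ of norm at most $1$. As $\va$ has only countably many discontinuities, we can pass to the limit in the almost invariance of our averages and obtain $\lambda_{Tx}=e(\xi)(S_{\va(x)})_*\lambda_x$ a.e.

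For $g\in C(Y)$, put $\Psi(x,t)=\int g(S_{-t}y)\,d\lambda_x(y)$. Then $\Psi(Tx,t+\va(x))=e(\xi)\Psi(x,t)$. By ergodicity, a power of $\Psi$ is a.e.\ constant. Since $\Psi$ is continuous in $t$, it does not depend on $t$, so it is a function on $\T$ with $\Psi\circ T=e(\xi)\Psi$. If $\xi\neq0$, this forces $\Psi=0$, whence $\lambda=0$. If $\xi=0$, then $\Psi$ is constant, so $\lambda_x$ is a.e.\ equal to one $\cs$-invariant probability measure.
\end{proof}

\section{The von Mangoldt function and its model}
\subsection{Input from number theory}
Let $\Lambda$, $\mob$ and $\eul$ be the functions of von Mangoldt, M\"obius and Euler. For a large integer $N$, set
$$
z=\exp((\log N)^{1/10}),\quad\Pi=\prod_{p<z}p,\quad\Lambda^\sharp(n)=\frac{\Pi}{\eul(\Pi)}\raz_{(n,\Pi)=1},\quad\ell=[N^{2/5}].
$$
The only deep result that we use is the following. It is the case of linear phases in \cite[Theorem~1.1(ii)]{MRSTT}, with the trivial bound applied on the exceptional set.

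\begin{Prop}[\cite{MRSTT}]\label{p:mrstt}
For each $C>0$,
$$
\E_{N\leq n_0<2N}\ \sup_{\theta\in\T}\Big|\E_{n_0<n\leq n_0+\ell}\,(\Lambda-\Lambda^\sharp)(n)e(\theta n)\Big|\ll_C\log^{-C}N.
$$
\end{Prop}

We also need three classical facts.
\begin{enumerate}[(F1)]
\item {\em The large sieve} \cite[Chapter~7]{IK}. If each arc of length $1/M$ contains at most $\cn$ of the points $\theta_j\in\T$, counted with multiplicity, then $\sum_{m\leq M}|\sum_jc_je(m\theta_j)|^2\ll M\cn\sum_j|c_j|^2$. The dual inequality holds as well.
\item {\em A consequence of Weil's bound for Kloosterman sums} (see \cite{Sh}). If $(v,q)=1$ and $\ci_1,\ci_2$ are intervals of at most $q$ integers, then $dl\equiv v\pmod q$ has $O(|\ci_1||\ci_2|/q+q^{3/4})$ solutions $(d,l)\in\ci_1\times\ci_2$.
\item {\em The fundamental lemma of the sieve} \cite[Lemma~6.3]{IK}. For $2\leq z_0\leq N^{1/100}$ there are weights $|\lambda_d|\leq1$, supported on $d\leq N^{1/10}$ composed of primes from $(z_0,N^{1/100}]$, with the following properties. The function $\Upsilon(n)=\sum_{d\mid n}\lambda_d$ is non-negative, it equals $1$ if $n$ has no prime factor in this range, and $\sum_d\lambda_d/d\ll\log z_0/\log N$.
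\end{enumerate}

\subsection{Rational frequencies}
Let $\Xi_K$ be the set of rational points of $\T$ whose reduced denominator is in $[K,2K)$; note that $|\Xi_K|\ll K^2$. From now on, $K$ runs over the powers of $2$ in $[2,N^{1/30}]$.

\begin{Lemma}\label{l:model}
For each scalar or matrix-valued sequence $u$,
$$
|\E_N(\Lambda^\sharp-1)u|\ll\sum_K\frac{\log K}K\sum_{\xi\in\Xi_K}|\widehat u_N(\xi)|+e^{-\sqrt{\log N}}\max_{N<n\leq2N}|u(n)|.
$$
\end{Lemma}
\begin{proof}
Let $\mathbf c_t(n)$ be the sum of $e(\xi n)$ over all $\xi\in\T$ with denominator $t$. Then
$$\Lambda^\sharp=\prod_{p<z}\Big(1-\frac{\mathbf c_p}{p-1}\Big)=\sum_{t\mid\Pi}\frac{\mob(t)}{\eul(t)}\mathbf c_t.$$
Since $\eul(t)\gg t/\log t$, the terms with $2\leq t\leq N^{1/30}$ are covered by the first sum. With $s=1/\log z$, the remaining terms $t>1$ are bounded at $n$ by
$$
N^{-s/30}\prod_{p<z}\Big(1+\frac{3|\mathbf c_p(n)|}{p-1}\Big)\ll N^{-s/30}\,4^{\omega(n)}\log^3z,
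$$
where $\omega(n)$ is the number of prime divisors of $n$. Finally, $\E_N4^{\omega(n)}\ll\log^3N$.
\end{proof}

The large sieve bounds the inner sum above by $O(K)$ for any bounded $u$, which is just not enough. For cocycles we can save a power of $K$.

\begin{Lemma}\label{l:farey}
If $\Var\Phi\leq V$ and $\ci$ is an interval with $|\ci|\geq K^{25}$, then
$$\sum_{\xi\in\Xi_K}\big|\E_{n\in\ci}\,e(\xi n)A(n)\big|\ll(1+V)K^{4/5}.$$
\end{Lemma}
\begin{proof}
Pass to the entries of $A$ and choose signs. It is then enough to show that $|\E_{n\in\ci}f(n)A(n)|\ll(1+V)K^{-1/5}$ whenever $f(n)=\sum_{\xi\in\Xi_K}c_\xi e(\xi n)$ with $|c_\xi|\leq1/K$. Note that $|f|\ll K$.

Choose coprime $a,q$ with $q\leq K^{16}$ and $|q\alpha-a|\leq K^{-16}$. Let $h,h',j,j'$ run over $[1,K^7]$. Replacing $n$ by $n+h+jq$ changes our average by $O(1/K)$. Put
$$\Gamma_j(n)=A(n)^{-1}A(n+jq)=\Gamma(n)\Gamma(n+q)\cdots\Gamma(n+(j-1)q).$$
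By Lemma~\ref{l:bloch}(i), $\E_{n\in\ci}|\Gamma_j(n+h)-\Gamma_j(n)|\ll hjVK^{-16}\leq VK^{-2}$. Therefore
$$
\E_{n\in\ci}f(n)A(n)=\E_{n\in\ci}\E_{h,j}\,f(n+h+jq)A(n+h)\Gamma_j(n)+O((1+V)/K).
$$
For a fixed $n$, each entry of $A(n+h)\Gamma_j(n)$ is a sum of $k$ products $u(h)v(j)$ with $|u|,|v|\leq1$. Two applications of the Cauchy--Schwarz inequality bound $|\E_{h,j}f(n+h+jq)u(h)v(j)|^4$ by
\begin{multline*}
\E_{h,h',j,j'}\,f(n+h+jq)\overline{f(n+h'+jq)f(n+h+j'q)}f(n+h'+j'q)\\
\leq K^{-4}\sum_{\xi_1,\ldots,\xi_4\in\Xi_K}\big|\E_he(h(\xi_1-\xi_3))\;\E_{h'}e(h'(\xi_4-\xi_2))\;\E_je(jq(\xi_1-\xi_2))\big|.
\end{multline*}
The three frequencies have denominators at most $4K^2$. So each of the three averages is $O(K^{-5})$ unless its frequency vanishes, and the quadruples with a non-vanishing frequency contribute $O(1/K)$.

It remains to count the pairs with $q\xi_1=q\xi_2$. Fix $\xi_1$ and let $t$ be the denominator of $q\xi_1$. The denominator of $\xi_2$ equals $tg$, where $g$ is its greatest common divisor with $q$. For a given $g$, the numerator of $\xi_2$ is determined modulo $t$, which leaves at most $g<2K$ choices. Since $q$ has $O(K^{1/5})$ divisors, these pairs contribute $O(K^{-4}K^2K^{6/5})=O(K^{-4/5})$.
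\end{proof}

\begin{Prop}\label{p:crit}
Consider a family of sequences $b$ with $|b|\leq1$. Assume that, uniformly over the family:
\begin{enumerate}[(a)]
\item $\E_N(\Lambda-\Lambda^\sharp)b\to0$;
\item $\sum_{\xi\in\Xi_K}|\widehat b_N(\xi)|\ll K^{1-c}$ for some $c>0$, all $N$ and all $K\leq N^{1/30}$;
\item $\widehat b_N(\xi)\to0$ for each rational $\xi\neq0$.
\end{enumerate}
Then $\frac1{\pi(N)}\sum_{p\leq N}b(p)-\frac1N\sum_{n\leq N}b(n)\to0$ uniformly over the family.
\end{Prop}
\begin{proof}
By Lemma~\ref{l:model} and dominated convergence, (b) and (c) give $\E_N(\Lambda^\sharp-1)b\to0$. Hence $\E_N(\Lambda-1)b\to0$ by (a). Now sum over dyadic intervals and use the classical prime number theorem.
\end{proof}

\section{Cocycles of bounded variation and the primes}
\subsection{The main result}
\begin{Th}\label{t:main}
Fix $k\geq1$ and $C\geq1$, and let $W=\lceil\log^CN\rceil$. Consider at most $W$ cocycles $\Phi_s\colon\T\to U(k)$ over $T$ with $\Var\Phi_s\leq W$, and matrices $E_s$ with $|E_s|\leq W$. Let $x\in\T$ and assume that
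$$b(n)=\sum_s\langle\Phi_s^{(n)}(x),E_s\rangle$$
satisfies $|b(n)|\leq1$ for $1\leq n\leq3N$. Then
$$
|\E_N(\Lambda-\Lambda^\sharp)b|\ll_{k,C}\frac{\log\log N}{\sqrt{\log N}},
$$
uniformly in $\alpha$, $x$, $\Phi_s$ and $E_s$.
\end{Th}

Throughout this section $N$ is large, the constants may depend on $C$, and
$$
J=W^{300},\qquad P=J^{20},\qquad\delta=W/J,\qquad Z=\sqrt N/P^5.
$$
Thus $W$, $J$ and $P$ are of the size of fixed powers of $\log N$. Let $\cz$ be the set of integers with no prime factor $\leq Z$. By Dirichlet's theorem, choose coprime $a,q$ with
\beq\label{dir}
q\leq N/P,\qquad|q\alpha-a|\leq P/N,
\eeq
and set
$$L=\big[\min(q,\sqrt N)/P^3\big].$$
We use the letters $\Phi$, $A$, $\Gamma$, $\sigma$ for the objects attached to any one of the cocycles $\Phi_s$. By Lemma~\ref{l:bloch},
\beq\label{totvar}
\var(\ci)\ll WP\quad\text{whenever }|\ci|\ll N.
\eeq

\subsection{Filtering the spectral measure}
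For a finitely supported $w\colon\Z\to\C$, write $\widehat w(\theta)=\sum_iw(i)e(i\theta)$ and $(w\star u)(n)=\sum_iw(i)u(n+i)$.

\begin{Lemma}\label{l:filter}
Assume that $q\geq P^{40}$. There is $w$, supported in $[-L,L]$, with $0\leq\widehat w\leq1$ and $\sum_i|w(i)|\ll J$, such that for each of our cocycles:
\begin{enumerate}[(i)]
\item the measure $\sigma^\flat=\widehat w^2\sigma$ satisfies $\E_{|h|\leq L}|\widehat{\sigma^\flat}(h)|\ll\delta^{1/2}$;
\item $A-w\star A$ is a sum of at most $J$ sequences $e(n\theta_j)u_j(n)$, where $|u_j(n)|\ll J$ and $|u_j(n+1)-u_j(n)|\ll J^2/L$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Divide $\T$ into $L$ equal arcs. Call an arc {\em heavy} if the sum of the spectral measures of all $\Phi_s$ gives it mass greater than $\delta$. There are at most $W/\delta=J$ heavy arcs; choose a point $\theta_j$ in each. Let $H=[L/J]$ and
$$\psi(\theta)=|\E_{1\leq i\leq H}\,e(i\theta)|^2=\sum_{|i|<H}\psi_ie(i\theta),\qquad\psi_i=\frac1H\Big(1-\frac{|i|}H\Big).$$
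Define $w_j$ by $\widehat w_j(\theta)=\prod_{j'\leq j}(1-\psi(\theta-\theta_{j'}))$, with $\widehat w_0=1$, and let $w$ be the last of them. Each $w_j$ is supported in $[-L,L]$, $0\leq\widehat w_j\leq1$, and
$$\int(1-\widehat w_j)^2\,d\mu\leq J\int\psi\,d\mu=J/H.$$
By the Parseval and Cauchy--Schwarz inequalities, $\sum_i|w_j(i)|\ll1+(LJ/H)^{1/2}\ll J$.

On a heavy arc, $\widehat w\ll(H/L)^2\leq J^{-2}$. Hence $\sigma^\flat$ gives mass $O(\delta)$ to each of the $L$ arcs. Majorizing by a Fej\'er kernel, we get
$$
\E_{|h|\leq L}|\widehat{\sigma^\flat}(h)|^2\ll\iint\min\big(1,(L\|\theta-\theta'\|)^{-2}\big)\,d\sigma^\flat(\theta)\,d\sigma^\flat(\theta')\ll\delta,
$$
which proves (i). Next, $1-\widehat w(\theta)=\sum_j\widehat w_{j-1}(\theta)\psi(\theta-\theta_j)$. This gives (ii) with
$$u_j(n)=\sum_i\psi_i\,e(-(n+i)\theta_j)\,(w_{j-1}\star A)(n+i),$$
because $\sum_i\psi_i=1$ and $\sum_i|\psi_i-\psi_{i-1}|\ll1/H$.
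\end{proof}

If $q<P^{40}$, we take $w=0$. In both cases, put
$$
B=w\star A,\qquad A^\sharp=A-B,\qquad b^\flat=w\star b,\qquad b^\sharp=b-b^\flat.
$$

\subsection{The structured part}
\begin{Lemma}\label{l:local}
For each $N\leq n_0<2N$ there is a trigonometric polynomial $t_{n_0}(n)=\sum_\theta c_\theta e(\theta n)$ with $\sum_\theta|c_\theta|\ll P^{41}$, such that
$$\E_{N\leq n_0<2N}\ \max_{n_0<n\leq n_0+\ell}|b^\sharp(n)-t_{n_0}(n)|\ll N^{-1/6}.$$
\end{Lemma}
\begin{proof}
Write $n=n_0+i+jq$ with $1\leq i\leq q':=\min(q,\ell)$ and $0\leq j<\ell$. We approximate $A^\sharp(n)$ by $A^\sharp(n_0+i)\Gamma(n_0)^j$. If $q\geq\ell$, then $j=0$ and there is no error. Otherwise $L<\ell$, and by Lemma~\ref{l:bloch}(ii) the error is $O(J\ell\var([n_0-\ell,n_0+2\ell]))$. By \eqref{totvar}, its average over $n_0$ is $O(JWP\ell^2/N)=O(JWPN^{-1/5})$.

Let $\Gamma(n_0)=\sum_\iota e(q\vartheta_\iota)Q_\iota$ be the spectral decomposition. Then
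$$
A^\sharp(n_0+i)\Gamma(n_0)^j=\sum_\iota e(\vartheta_\iota(n-n_0))\cdot\big[e(-\vartheta_\iota i)A^\sharp(n_0+i)Q_\iota\big].
$$
Extend the bracket by zero to $1\leq i\leq q$, and expand it in the characters of $\Z/q\Z$. If $q<P^{40}$, the sum of the norms of the coefficients is at most $P^{40}$.

If $q\geq P^{40}$, then $q'/L\ll P^3$. By Lemma~\ref{l:filter}(ii), the bracket is then a sum of at most $J$ terms $e(\theta i)u(i)$, where $u$ has supremum and total variation $O(J^2P^3)$. By partial summation, the coefficient of $e(ri/q)$ in such a term is $O(J^2P^3\min(1,(q\|\theta-r/q\|)^{-1}))$. So the sum of the norms of the coefficients is $O(J^3P^3\log N)$.

Pairing with $E_s$ and summing over $s$ costs a factor $W^2$.
\end{proof}

\begin{Lemma}\label{l:sharp}
We have
$$
|\E_N(\Lambda-\Lambda^\sharp)b^\sharp|\ll\frac1{\log N}\qquad\text{and}\qquad\E_N\raz_\cz|b^\flat|^2\ll\frac{\log\log N}{\log N}.
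$$
\end{Lemma}
\begin{proof}
All the sequences involved are bounded by powers of $\log N$. Hence, up to an error $O(N^{-1/7})$, we can replace $\E_N$ by the average over the windows $(n_0,n_0+\ell]$, and replace $b^\sharp$ by $t_{n_0}$ on each window. The first estimate now follows from Proposition~\ref{p:mrstt}.

For the second one, take $\Upsilon$ from (F3) with $z_0=P^{90}$, so that $\raz_\cz\leq\Upsilon$. Expand $\Upsilon(n)=\sum_\zeta\Upsilon_\zeta e(\zeta n)$, where $\zeta$ runs over the fractions with denominator at most $N^{1/10}$. Here $\Upsilon_\zeta$ is the sum of $\lambda_d/d$ over the multiples $d$ of the denominator of $\zeta$. Thus
$$\Upsilon_0\ll\frac{\log\log N}{\log N},\qquad|\Upsilon_\zeta|\ll\frac{\log N}{z_0}\quad\text{for }\zeta\neq0.$$
The points $\zeta$ are $N^{-1/5}$-separated. So, on a window, $\sum_\zeta|\E_ne((\theta+\zeta)n)|\ll1$ for every $\theta$, and therefore
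$$
\E_n\Upsilon(n)|t_{n_0}(n)|^2=\Upsilon_0\,\E_n|t_{n_0}(n)|^2+O(P^{82}\log N/z_0).
$$
Averaging over $n_0$ gives $\E_N\raz_\cz|b^\sharp|^2\ll\Upsilon_0\,\E_N|b^\sharp|^2+1/P$. Since $0\leq1-\widehat w\leq1$ and $|b|\leq1$ on $[1,3N]$, Parseval's identity gives $\E_N|b^\sharp|^2\ll1$. Finally, $\E_N\raz_\cz|b|^2\leq\E_N\Upsilon\ll\log\log N/\log N$.
\end{proof}

\subsection{Correlations of the filtered sequence}
In this and the next subsection we assume that $q\geq P^{40}$.

\begin{Lemma}\label{l:corr}
There are a $q$-periodic sequence $\ce\geq0$ of mean $O(P^{-1/2})$ and trigonometric polynomials $g_h$, $|h|\leq L$, of degree less than $PL$, such that $|g_h|\ll J^2$, $\int g_h\,d\mu=\widehat{\sigma^\flat}(h)$ and
$$
|\langle B(n+h),B(n)\rangle-g_h(na/q)|\leq\ce(n)\quad\text{for }|n|\leq10N,\ |h|\leq L.
$$
\end{Lemma}
\begin{proof}
As in \eqref{corr}, $\langle B(n+h),B(n)\rangle=\kappa_h^\flat(T^nx)$, where
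$$\kappa_h^\flat=\sum_{i,i'}w(i)\overline{w(i')}\langle\Phi^{(h+i)},\Phi^{(i')}\rangle.$$
We have $|\kappa^\flat_h|\ll J^2$, $\int\kappa_h^\flat\,d\mu=\widehat{\sigma^\flat}(h)$ and
$$
|\kappa_h^\flat(y)-\kappa_h^\flat(y')|\ll J^2\sum_{|i|\leq2L}|\Phi(T^iy)-\Phi(T^iy')|.
$$
Let $\mathcal K$ be the Fej\'er kernel of order $PL$, and put $g_h(y)=\int\kappa_h^\flat(x+y-t)\mathcal K(t)\,dt$. By \eqref{dir}, $|n\alpha-na/q|\leq10P/q$. So we can take for $\ce(n)$ a constant multiple of
$$
J^2\sum_{|i|\leq2L}\int\Var\Big(x+i\alpha+\frac{na}q,\ \frac{10P}q+\|t\|\Big)\mathcal K(t)\,dt.
$$
By \eqref{cover}, the mean of $\ce$ is
$$\ll J^2LW\Big(\frac Pq+\frac{\log N}{PL}\Big)\ll\frac{J^2W\log N}P\ll P^{-1/2}.\qedhere$$
\end{proof}

\begin{Lemma}\label{l:flatmodel}
$|\E_N\Lambda^\sharp B|\ll W^{-4}$.
\end{Lemma}
\begin{proof}
The degree of $g_h$ is less than $q$, so the mean of $g_h(na/q)$ over a period is $\widehat{\sigma^\flat}(h)$. As $q\leq N/P$, Lemma~\ref{l:corr} gives $\E_N\langle B(n+h),B(n)\rangle=\widehat{\sigma^\flat}(h)+O(P^{-1/2})$ for $|h|\leq L$. By van der Corput's inequality and Lemma~\ref{l:filter}(i), $|\widehat B_N(\xi)|\ll\delta^{1/4}$ for all $\xi\in\T$.

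On the other hand, $\widehat B_N(\xi)=\widehat w(-\xi)\widehat A_N(\xi)+O(JN^{-1/2})$. Together with Lemma~\ref{l:farey}, this yields
$$\sum_{\xi\in\Xi_K}|\widehat B_N(\xi)|\ll\min\big(K^2\delta^{1/4},WK^{4/5}\big).$$
Apply Lemma~\ref{l:model}, splitting the sum at $K=\delta^{-1/8}$. We obtain $|\E_N\Lambda^\sharp B|\ll W\delta^{1/48}\ll W^{-4}$.
\end{proof}

\subsection{Bilinear sums}
\begin{Prop}\label{p:bil}
Let $D$ be an integer, $z\leq D\leq Z$, and let $M=2N/D$. If $|\gamma_d|,|\beta_m|\leq1$ and $\gamma_d$ is supported on the primes in $[D,2D)$, then
$$\Big|\sum_d\sum_{m\leq M}\gamma_d\beta_mB(dm)\Big|\ll NW^{-10}.$$
\end{Prop}
\begin{proof}
Note that $P\leq D\leq\sqrt N\leq M$. The primes dividing $q$ contribute $O(JM\log N)$, which is negligible. Let $\cd$ be the set of the other primes in $[D,2D)$. We write $[v]_q$ for the residue of $v$ modulo $q$ of least absolute value.

\smallskip
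{\em Step 1. Cells.} We will choose integers $I,U$ and a number $\rho\gg P$. We cover $[D,2D)$ by disjoint intervals $\cj=[d_0,d_0+I)\subset[D,3D)$ and, for each $\cj$, we partition $[1,M]$ into $O(M/\rho)$ sets called cells.

{\em Case I: $D\leq L/P$.} Take $I=D$ and $\rho=U=[L/(2D)]$. There is one interval $\cj$, and the cells are intervals of length $U$.

{\em Case II: $D>L/P$.} Since $D\leq Z$, this forces $q<\sqrt N$, so $L\asymp q/P^3$ and $q<M$. Take
$$U=P^5,\qquad I=[L/(2U)]\asymp q/P^8,\qquad\rho=UL/q\asymp P^2.$$
Divide $\T$ into $O(q/L)$ arcs of length at most $L/(2q)$. To form the cells, cut $[1,M]$ into intervals of length $U$, and split each of them according to the arc containing $d_0m/q$.

Let $m,m'$ lie in one cell and let $r=m'-m$. In Case I, $|dr|\leq L$ for $d\in\cj$. In Case II, $|[d_0r]_q|\leq L/2$ and $|(d-d_0)r|\leq L/2$. Thus, in both cases, $dr-[dr]_q$ does not depend on $d\in\cj$, and $r$ belongs to
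$$\crr_\cj:=\{r:\ |r|<U\text{ and }|[dr]_q|\leq L\text{ for all integers }d\in\cj\}.$$
Moreover,
\beq\label{count}
L(1+DU/q)\ll D\rho\qquad\text{and}\qquad I\sum_\cj|\crr_\cj|\ll D\rho.
\eeq
In Case I both bounds are immediate. In Case II the first one holds because $L<DP$. For the second, fix $0<|r|<U$. If $d<3D$ and $|[dr]_q|\leq L$, then $dr$ lies in one of $O(1+D|r|/q)$ intervals of length $2L$, so there are $O(L/|r|+DL/q)$ such $d$. Summing over $r$ and including $r=0$, we get $O(D+L\log U+D\rho)=O(D\rho)$.

\smallskip
{\em Step 2. Removing multiples of $q$.} Choose a point $m_\cc$ in each cell $\cc$. For $d\in\cj$ and $m\in\cc$, put
$$n(d,m)=dm_\cc+[d(m-m_\cc)]_q.$$
Then $dm=n(d,m)+j_mq$, where $j_m$ does not depend on $d\in\cj$. Since $2L<q/2$, for $m,m'\in\cc$ we have
\beq\label{diff}
n(d,m')-n(d,m)=[d(m'-m)]_q.
\eeq
In Case I, $j_m=0$. In Case II, $|j_m|\ll DU/q$ and $DU,L\leq M$, so Lemma~\ref{l:bloch}(ii) gives
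$$
\big|B(dm)-B(n(d,m))\Gamma(d_0m)^{j_m}\big|\ll J\,\frac{DU}q\,\var([dm-6IM,dm+6IM]).
$$
For a fixed $d$, each integer lies in $O(IM/D)$ of these intervals. By \eqref{totvar}, the sum of the errors over $d$ and $m$ is $O(JWP\cdot DM\cdot IU/q)=O(NJWP^{-2})$, which is negligible.

The matrix $\Gamma(d_0m)^{j_m}$ does not depend on $d\in\cj$, so we can absorb its entries, one at a time, into $\beta_m$. It is therefore enough to estimate
$$
S=\sum_\cj\sum_{d\in\cj\cap\cd}\sum_\cc\Big|\sum_{m\in\cc}\beta'_mB(n(d,m))\Big|,
$$
where $|\beta'_m|\leq1$ and $\beta'_m$ may depend on $\cj$, but not on $d$.

\smallskip
{\em Step 3. The Cauchy--Schwarz inequality.} There are $O(DM/\rho)$ pairs $(d,\cc)$. Apply the Cauchy--Schwarz inequality, expand the square and move the sum over $d$ inside. By \eqref{diff}, Lemma~\ref{l:corr} and the congruence $n(d,m)\equiv dm\pmod q$,
$$
S^2\ll\frac{DM}\rho\sum_\cj\sum_{r\in\crr_\cj}\sum_{m\leq M}\bigg(\Big|\sum_{d\in\cj\cap\cd}g_{[dr]_q}\Big(\frac{dma}q\Big)\Big|+\sum_{d\in\cj\cap\cd}\ce(dm)\bigg).
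$$
Split the triple sum as $S_1+S_2+S_3$. Here $S_1$ comes from $\ce$, $S_2$ from the constant terms of the polynomials $g_h$, and $S_3$ from their other terms.

For each $\cj$ we have $\sum_{d\in\cj\cap\cd}\sum_m\ce(dm)\ll IMP^{-1/2}\log N$. In Case I this holds because each $n\leq4N$ has $O(\log N)$ prime divisors. In Case II it holds because $(d,q)=1$ and $M>q$. By \eqref{count},
$$S_1\ll DM\rho\,P^{-1/2}\log N.$$

In $S_2$, the terms with $r=0$ give $O(DM)$. An integer $v$ with $0<|v|\leq2DU$ has $O(\log N)$ representations $v=dr$ with $d$ prime, and a class modulo $q$ contains $O(1+DU/q)$ such integers. By Lemma~\ref{l:filter}(i) and \eqref{count},
\begin{align*}
S_2&\ll DM+M(1+DU/q)\log N\sum_{|h|\leq L}|\widehat{\sigma^\flat}(h)|\\
&\ll DM\rho\,\big(P^{-1}+\delta^{1/2}\log N\big).
\end{align*}

\smallskip
{\em Step 4. The non-zero frequencies.} Fix $\cj$ and $r$. The frequencies in the variable $m$ are the points
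$$lda/q,\qquad d\in\cj\cap\cd,\quad0<|l|<PL.$$
We claim that each arc of length $1/M$ contains at most $\cn$ of them, where
\beq\label{mult}
\cn\ll IP^{-1/2}.
\eeq

In Case I, the number of integers $0<|v|\leq2DPL$ with $va/q$ in a given arc is $O((1+DPL/q)(1+q/M))$. Each of them has $O(\log N)$ representations $v=ld$. By \eqref{dir} and the definition of $L$,
$$
\frac{\cn}{D}\ll\Big(\frac1D+\frac q{DM}+\frac{PL}q+\frac{PL}M\Big)\log N\ll\frac{\log N}P.
$$

In Case II, an arc contains at most one multiple of $1/q$, so we have to count the solutions of $ld\equiv v\pmod q$ for a given $v$. As $(d,q)=1$, each solution has $(l,q)=(v,q)=:g$, and $g<PL\leq q/P^2$. Put $q_1=q/g>P^2$. Then
$$(l/g)\,d\equiv v/g\pmod{q_1},\qquad(v/g,q_1)=1,\qquad|l/g|<q_1/P^2.$$
Cut $\cj$ into at most $1+I/q_1$ intervals of length at most $q_1$. By (F2),
$$\cn\ll IP^{-2}+(1+I/q_1)q_1^{3/4}\ll IP^{-1/2},$$
where we used $q^{3/4}\leq q/P^{10}\ll I/P^2$. This proves \eqref{mult}.

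The squares of the moduli of the coefficients of each $g_h$ add up to $O(J^4)$. By the Cauchy--Schwarz inequality in $m$, (F1) and \eqref{mult}, the contribution of our $\cj$ and $r$ to $S_3$ is $O(M(\cn IJ^4)^{1/2})=O(MIJ^2P^{-1/4})$. Hence, by \eqref{count},
$$S_3\ll DM\rho\,J^2P^{-1/4}.$$
Altogether, $S^2\ll N^2(\delta^{1/2}\log N+J^2P^{-1/4})\ll N^2W^{-20}$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
If $q<P^{40}$, then $b=b^\sharp$ and Lemma~\ref{l:sharp} gives the result. Assume that $q\geq P^{40}$. By Lemmas~\ref{l:sharp} and~\ref{l:flatmodel}, we only need to estimate $\E_N\Lambda b^\flat$.

Let $\omega^*(m)$ be the number of primes in $[z,Z]$ dividing $m$. If $n$ is not divisible by the square of such a prime, we have Ramar\'e's identity
$$
\raz_{(n,\Pi)=1}-\raz_\cz(n)=\sum_{\substack{dm=n\\ d\in[z,Z]\text{ prime}}}\frac{\raz_{(m,\Pi)=1}}{1+\omega^*(m)}.
$$
There are $O(N/z)$ other integers $n\leq2N$, and for them both sides lie in $[0,1]$. Multiply by $B(n)$, sum over $N<n\leq2N$ and split the range of $d$ dyadically. The condition $N<dm\leq2N$ is removed by Perron's formula, which twists the coefficients by $d^{it}$ and $m^{it}$ and costs a factor $O(\log N)$. By Proposition~\ref{p:bil},
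$$|\E_N(\raz_{(n,\Pi)=1}-\raz_\cz)B|\ll W^{-8}.$$
With Lemma~\ref{l:flatmodel}, this gives $|\E_N\raz_\cz B|\ll W^{-4}$. Summing over $s$, we obtain
\beq\label{rough}
\log N\cdot|\E_N\raz_\cz b^\flat|\ll W^{-1}\leq1/\log N.
\eeq

An element of $\cz\cap(N,2N]$ is a prime or a product of two primes greater than $Z$. By the estimates of Chebyshev and Mertens, the number of such products is
$$\ll\frac N{\log N}\sum_{Z<p\leq\sqrt{2N}}\frac1p\ll\frac{N\log\log N}{\log^2N}.$$
Hence $\E_N\raz_\cz(\Lambda-\log N)^2\ll\log\log N$. By the Cauchy--Schwarz inequality and Lemma~\ref{l:sharp},
$$
|\E_N\raz_\cz(\Lambda-\log N)b^\flat|\ll\frac{\log\log N}{\sqrt{\log N}}.
$$
Outside $\cz$, the function $\Lambda$ is non-zero at only $O(\sqrt N)$ points of $(N,2N]$. Together with \eqref{rough}, this completes the proof. \qed

\section{Applications -- prime number theorems}
\subsection{Rokhlin extensions. Proof of Theorem~A}\label{s:rok}
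By averaging along the flow, we see that the functions $F(x,y)=e(lx)g(y)$, where $|g|\leq1$ and all the maps $t\mapsto g(S_ty)$ are $1$-Lipschitz, span a dense subspace of $C(\T\times Y)$. Fix such an $F$ and consider the family of all sequences $b(n)=F(\tfs^n(x,y))$. This family is invariant under the shift. The constants below may depend on $\va$.

\begin{Lemma}\label{l:fejer}
Let $X\geq2$ and $0<\eta\leq1$. For each $b$ in the family there is a sequence $b'$ with $|b'|\leq1$ and $|b(n)-b'(n)|\ll\eta$ for $0\leq n\leq X$, of the form
$$b'(n)=\sum_sc_s\Phi_s^{(n)}(x),\qquad|c_s|\leq1,\quad\Phi_s\colon\T\to U(1),\quad\Var\Phi_s\ll\eta^{-2},$$
where the sum has $O(\eta^{-2}\log^CX)$ terms.
\end{Lemma}
\begin{proof}
Let $\Theta=1+C\log^C(X+2)$. Extend the function $t\mapsto g(S_ty)$ by reflection from $[-\Theta,\Theta]$ to a $4\Theta$-periodic, $1$-Lipschitz function. Its Fej\'er mean $\psi$ of order $\lceil\Theta\eta^{-2}\rceil$ is bounded by $1$, has coefficients bounded by $1$, and approximates it within $O(\eta^2\log(2/\eta))$. Put $b'(n)=e(lx+ln\alpha)\psi(\va^{(n)}(x))$ and use \eqref{growth}. The cocycles are $\Phi_s=e(l\alpha+s\va/(4\Theta))$, $|s|\leq\Theta\eta^{-2}$.
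\end{proof}

We check the assumptions of Proposition~\ref{p:crit}. For (a), take $X=3N$ and $\eta=1/\log N$, and apply Theorem~\ref{t:main} to $b'$. The error $b-b'$ is harmless because $\E_N(\Lambda+\Lambda^\sharp)\ll\log z=o(\log N)$.

For (b), cut $(N,2N]$ into intervals of lengths between $K^{25}$ and $2K^{25}$. On each of them, apply Lemma~\ref{l:fejer} to the corresponding shift of $b$, with $X=2K^{25}$ and $\eta=K^{-1/25}$. Use Lemma~\ref{l:farey} for the terms of $b'$, and the Cauchy--Schwarz inequality with the dual form of (F1) for $b-b'$. This gives
$$
\sum_{\xi\in\Xi_K}|\widehat b_N(\xi)|\ll\eta^{-4}K^{4/5}\log^CK+\eta K\ll K^{24/25}\log^CK.
$$

Condition (c) is Lemma~\ref{l:rok}, and the first assertion of Theorem~A follows. The same lemma identifies the limit when $\cs$ is uniquely ergodic. \qed

\subsection{From flows to homeomorphisms. Proof of Corollary~B}
Let $\va(x)=\{x\}-\frac12$, so that $c_n=\va^{(n)}(0)$ and Theorem~A applies. As in \cite{KL}, we pass to the suspension flow $\widetilde R$ of $R$. It is continuous and uniquely ergodic, and $\widetilde R_t(y,0)=(R^{[t]}y,\{t\})$. By Theorem~A, the points $\widetilde R_{c_p}(y,0)$ are equidistributed. The function $(y,s)\mapsto g(y)$ is bounded and continuous outside the null set $\{s=0\}$, which gives \eqref{homeo}.

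For \eqref{lip}, let $Y$ be the space of all $1$-Lipschitz functions $\psi\colon\R\to[-1,1]$, which is compact in the topology of locally uniform convergence. Apply the first part of Theorem~A to the translation flow on $Y$ and to $F(x,\psi)=\psi(0)$. \qed

\subsection{Compact group extensions. Proof of Theorem~C}\label{s:cpt}
By the Peter--Weyl theorem, it is enough to consider the entries of
$$\mathbf F(x,g)=e(lx)\chi(g),$$
where $\chi$ is an irreducible unitary representation and the pair $(l,\chi)$ is non-trivial. Put $\Phi=e(l\alpha)\,\chi\circ\va$. Then $\mathbf F(T_\va^n(x,g))=A(n)\mathbf F(x,g)$. Conditions (a) and (b) of Proposition~\ref{p:crit} follow from Theorem~\ref{t:main} and Lemma~\ref{l:farey}.

The spectral measure $\sigma$ of $\Phi$ is a multiple of the sum of the spectral measures of the entries of $\mathbf F$, and these entries have zero mean. By total ergodicity, $\sigma$ has no atom at a rational point, including $0$. The functions $\kappa_h$ are Riemann integrable. Hence \eqref{corr} and van der Corput's inequality give, for each $H\geq1$,
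$$
\limsup_{N\to\infty}\ \sup_x|\widehat A_N(\xi)|^2\leq k\int|\E_{1\leq h\leq H}\,e(h(\theta+\xi))|^2\,d\sigma(\theta).
$$
As $H\to\infty$, the right-hand side tends to $k\sigma(\{-\xi\})$, which vanishes for rational $\xi$. This proves (c). With $\xi=0$, it also shows that the averages over all integers tend to $0$. Proposition~\ref{p:crit} now gives the PNT.

Finally, let $G$ be connected and $T_\va$ ergodic, and let $f$ be an eigenfunction whose eigenvalue is a root of unity. Right translations commute with $T_\va$, so they multiply $f$ by a continuous character of $G$. A power of $f$ is constant, so this character has finite order and is therefore trivial. Thus $f$ is an eigenfunction of $T$, and its eigenvalue is $1$. Hence $T_\va$ is totally ergodic. \qed

\begin{Remark}
Let $\va\colon\T\to\R$ be an ergodic cocycle of bounded variation over any irrational rotation, with no assumption on its growth. For each $t\neq0$, the circle extension given by $t\va$ is ergodic, so Theorem~C yields $\frac1{\pi(N)}\sum_{p\leq N}e(t\va^{(p)}(x))\to0$. By the spectral theorem, $(\va^{(p)}(x))_p$ is an ergodic sequence, in the sense used in \cite{KL}, for every $x\in\T$.
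\end{Remark}

\section{Continuous cocycles over a typical irrational rotation}
Let $\mathcal P_h(N)$ be the set of $n\leq N-h$ such that $n$ and $n+h$ are both prime. We will use the classical estimates
\beq\label{twin}
|\mathcal P_h(N)|\ll\frac h{\eul(h)}\,\frac N{\log^2N},\qquad\E_{1\leq h\leq H}\Big(\frac h{\eul(h)}\Big)^2\ll1
\eeq
(see \cite[Chapter~6]{IK} for the first one).

\subsection{Proof of Theorem~D(i)}
Put
$$
X_N(\alpha)=\sum_{1\leq h\leq\log^2N}\ \sum_{0<|l|\leq\sqrt N}\Big|\sum_{n\in\mathcal P_h(N)}e(ln\alpha)\Big|^2.
$$
Then $\int X_N\,d\mu\ll N^{3/2}\log^2N$. By the Borel--Cantelli lemma, for almost every $\alpha$ we have $X_N(\alpha)\leq N^{7/4}$ for all large fifth powers $N$. Fix such an irrational $\alpha$; note that this condition does not involve the cocycle.

Let $\mathbf F$ and $\Phi$ be as in Subsection~\ref{s:cpt}. If $\chi$ is trivial, the required convergence is Vinogradov's theorem. Otherwise $\sigma$ is continuous, and $\omega_\Phi(\delta)=o(1/\log(1/\delta))$. Consecutive fifth powers near $N$ differ by $O(N^{4/5})$, so we may assume that $N$ is a fifth power. Fix a large constant $C_0$ and let $H=\lceil C_0\log N\rceil$. By van der Corput's inequality and \eqref{corr},
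$$
\Big|\sum_{p\leq N}A(p)\Big|^2\ll\frac NH\bigg(\pi(N)+\sum_{1\leq h\leq H}\Big|\sum_{n\in\mathcal P_h(N)}\kappa_h(T^nx)\Big|\bigg).
$$
For $h\leq H$, the function $\kappa_h$ differs from its Fej\'er mean of order $[\sqrt N]$ by $O(H\omega_\Phi(N^{-1/4})+N^{-1/4})=o(1)$. Expand this mean and apply the Cauchy--Schwarz and Bessel inequalities to its non-constant terms. We get
$$
\Big|\sum_{n\in\mathcal P_h(N)}\kappa_h(T^nx)\Big|\leq|\mathcal P_h(N)|\big(|\widehat\sigma(h)|+o(1)\big)+N^{7/8}.
$$
By Wiener's lemma, $\E_{1\leq h\leq H}|\widehat\sigma(h)|^2\to0$. So \eqref{twin} gives
$$\Big|\sum_{p\leq N}A(p)\Big|^2\ll\Big(\frac1{C_0}+o(1)\Big)\frac{N^2}{\log^2N}.$$
As $C_0$ is arbitrary, the result follows. \qed

\subsection{Proof of Theorem~D(ii)}
By \eqref{twin}, there is $\vep>0$ such that, for all large $N$, at least three quarters of the primes in $(N,2N]$ are at distance greater than $\vep\log N$ from all other primes. Call such primes {\em isolated}. Choose large integers $N_j$ of the form $[q/3]$, with $q$ a denominator of $\alpha$, such that $\log N_{j+1}\geq N_j^2$. The points $n\alpha$, $0\leq n<3N_j$, are then $1/(8N_j)$-separated. Hence the functions
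$$\tau_{j,n}(x)=\max(0,1-N_j^2\|x-n\alpha\|),\qquad0\leq n<3N_j,$$
have disjoint supports.

Let $\va_0(x)=x$, and suppose that $\va_{j-1}\colon\T\to\T$ has been defined. Choose $u_j\colon\Z\to[-\frac12,\frac12]$, supported within $\frac\vep2\log N_j$ of the isolated primes of $(N_j,2N_j]$, such that $|u_j(n+1)-u_j(n)|\leq1/(\vep\log N_j)$ for all $n$ and
$$u_j(p)\equiv-\va_{j-1}^{(p)}(0)\pmod1\quad\text{for each isolated }p\in(N_j,2N_j].$$
Put
$$
f_j=\sum_nu_j(n)\tau_{j,n},\qquad v_j=f_j\circ T-f_j=\sum_n(u_j(n+1)-u_j(n))\tau_{j,n},
$$
and $\va_j=\va_{j-1}+v_j$. Then $\|v_j\|_\infty\ll1/\log N_j$, so $\va_j$ converges uniformly to some $\va$. Moreover, $\omega_{v_j}(\delta)\ll\min(1,N_j^2\delta)/\log N_j$. The indices with $N_j\leq\delta^{-1/4}$ contribute $O(\delta^{1/2})$ to $\omega_\va(\delta)$, and the others contribute $O(1/\log(1/\delta))$.

The support of $f_j$ has measure $O(1/N_j)$. So $f=\sum_jf_j$ is almost everywhere a finite sum, and $\va=\va_0+f\circ T-f$ a.e. Thus $T_\va$ is isomorphic, over $T$, to the map $(x,y)\mapsto(x+\alpha,x+y)$, which has Lebesgue spectrum on $L^2(\T^2)\ominus L^2(\T)$. In particular, $\va$ creates no new eigenvalues.

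For an isolated $p\in(N_j,2N_j]$ we have $v_j^{(p)}(0)=f_j(p\alpha)-f_j(0)=u_j(p)$, so $\va_j^{(p)}(0)=0$ in $\T$. The later terms change this by at most $2N_j\sum_{i>j}\|v_i\|_\infty=O(1/N_j)$. Therefore
$$
\operatorname{Re}\sum_{N_j<p\leq2N_j}e(\va^{(p)}(0))\geq\Big(\frac12-o(1)\Big)\big(\pi(2N_j)-\pi(N_j)\big),
$$
and \eqref{pnt} fails for the function $e(y)$ at the point $(0,0)$. \qed

\end{document}
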